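\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Ran}{\mathsf{R}}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\begin{document}

\title[The Kato problem for Witten Laplacians]{The Kato square root problem for
Witten Laplacians and the $L^p$-analysis of perturbed Hodge--Dirac operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Kato square root problem for bounded measurable complex
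coefficients on complete weighted manifolds with non-negative Bakry--Emery Ricci
curvature. If the curvature is non-negative on forms of all degrees, we also
prove that the perturbed Hodge--Dirac operator $\dd+B^{-1}\delta B$ has a bounded
$H^\infty$-calculus in $L^p$: for every accretive $B$ when $p$ is close to $2$,
and for every $1<p<\infty$ when $B$ is close to the identity. No doubling
property and no bound on the weight or the injectivity radius is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a complete connected Riemannian manifold of dimension $n$, let
$\rho$ be a smooth strictly positive function on $M$, and put
$m(\dd x)=\rho(x)\ud x$. If $\delta$ denotes the adjoint of the exterior
derivative $\dd$ with respect to $m$, the \emph{Witten Laplacian}
$$L=\dd\delta+\delta\dd$$
is the square of the \emph{Hodge--Dirac operator} $D=\dd+\delta$. For the
Gaussian measure on $\mathbb R^n$ it acts on functions as the Ornstein--Uhlenbeck
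operator. Bakry \cite{Bakry} proved $L^p$-bounds for the Riesz transforms of $L$
under curvature conditions. Van Neerven and Versendaal \cite{NV} strengthened
this by showing that $D$ has a bounded $H^\infty$-calculus in $L^p$,
$1<p<\infty$, if the Bakry--Emery Ricci curvature is non-negative on forms of all
degrees.

In Euclidean space the calculus of $D$ is stable under rough perturbations. For
bounded measurable accretive $B$, Axelsson, Keith and McIntosh \cite{AKM} proved
that
$$D_B=\dd+B^{-1}\delta B$$
has a bounded $H^\infty$-calculus in $L^2$. This contains the solution of Kato's
square root problem by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian
\cite{AHLMT}, and it was extended to $L^p$ in \cite{FMP,HMP}. The purpose of this
paper is to establish such results in the setting of \cite{NV}. The terminology
is explained in Sections \ref{sec:calc} and \ref{sec:Witten}.

\begin{theorem}\label{thm:Kato}
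Suppose that $\mathrm{Ric}-\nabla^2\log\rho\ge0$. Let $B$ be a bounded measurable
field of endomorphisms of the complexified cotangent bundle with
$\re\inp{B\xi}{\xi}\ge\kappa|\xi|^2$, where $\kappa>0$. Then the square root of
the operator $\delta B\dd$ in $L^2(M,m)$ has domain $W^{1,2}(M,m)$, and
$$(Cn)^{-1}\|\dd u\|_2\le\|\sqrt{\delta B\dd}\,u\|_2\le Cn\|\dd u\|_2,$$
where $C$ depends only on $\kappa$ and $\|B\|_\infty$.
\end{theorem}

\begin{theorem}\label{thm:main}
Suppose that the Bakry--Emery Ricci curvature on $k$-forms is non-negative for
$1\le k\le n$, and let $B$ be a bounded measurable accretive field of
endomorphisms of $\Lambda TM$. Then $D_B$ is $R$-bisectorial and has a bounded
$H^\infty$-calculus in $L^p(\Lambda TM,m)$ in each of the following cases:
\begin{enumerate}
\item[\rm(i)] $B$ is arbitrary and $|p-2|<\varepsilon_B$;
\item[\rm(ii)] $1<p<\infty$ is arbitrary and $\|B-I\|_\infty<\varepsilon_p$.
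\end{enumerate}
The numbers $\varepsilon_B,\varepsilon_p>0$ may also depend on $(M,g,\rho)$. In
case {\rm(ii)} the angle and the bound of the calculus are uniform in $B$.
\end{theorem}

Both theorems apply to every smooth positive log-concave density on
$\mathbb R^n$. As a consequence, the Riesz transform $\sgn(D)$ on $L^p$ depends in
a Lipschitz manner on $L^\infty$-perturbations of the metric and the weight
(Corollary \ref{cor}). The case $B=I$ of Theorem \ref{thm:main} is the theorem
of \cite{NV}, which we use for $p\ne2$. Some restriction on the pair $(p,B)$ is
necessary already in the plane \cite{Auscher}; we do not determine the exact
range.

On non-compact manifolds, Kato estimates were obtained by Morris \cite{Morris}
for submanifolds with bounded second fundamental form, and by Bandara and
McIntosh \cite{BM} for bounded Ricci curvature and positive injectivity radius.
Auscher, Morris and Ros\'en \cite{AMR} removed the upper Ricci bound and admitted
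local $A_2$-weights; see also \cite{BR} for global estimates on cylinders. The
estimates of \cite{AMR,BM,Morris} are inhomogeneous and rely on uniform local
doubling, which fails even for the Gaussian measure. For Gaussian measures and
\emph{constant} coefficients the problem was studied by Maas and van Neerven
\cite{MN}. They showed that the estimate can fail in infinite dimensions, so it
cannot follow from dimension-free semigroup inequalities alone. The recent
curvature-free bounds for Riesz transforms in \cite{CJLL} concern self-adjoint
operators, whose $L^2$-estimate is an identity. To our knowledge, Theorems
\ref{thm:Kato} and \ref{thm:main} are new already for log-concave measures.

Our proof replaces cubes by heat kernel measures. To each point and scale we
attach a positive matrix, which records the averages that approximate solutions
of $\dd e=0$, $\delta Be=0$ can attain there. These matrices decrease along the
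heat flow, so their traces produce a Carleson measure. This takes the place of
the $T(b)$ stopping time argument. The construction is modelled on the
subadditive quantities of quantitative homogenisation \cite{AKMo}, and heat
kernel measures play a similar role in Bamler's work on Ricci flow \cite{Bamler}.
To pass to $L^p$ we prove an extrapolation theorem in which Wang's Harnack
inequality substitutes for doubling.

Sections \ref{sec:calc} and \ref{sec:Witten} collect the background material.
The quadratic estimate in $L^2$ and Theorem \ref{thm:Kato} are proved in Section
\ref{sec:L2}. The estimate is extended to $L^p$ in Section \ref{sec:Lp} and
applied to $D_B$ in Section \ref{sec:HD}.

We write $a\lesssim b$ if $a\le Cb$ with a constant $C$ independent of the
functions and scales involved, and $a\eqsim b$ if also $b\lesssim a$. Throughout,
$$t_j=\theta2^j,\qquad j\in\mathbb Z,$$
where $\theta>0$ is arbitrary. No constant depends on $\theta$.

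\section{$R$-boundedness and the $H^\infty$-functional calculus}\label{sec:calc}

We refer to \cite{HNVW} for the material in this section. All spaces are complex.
Operators are defined on $L^2$, and $L^p$-bounds refer to their restrictions to
$L^2\cap L^p$.

\subsection{$R$-boundedness}
For a sequence of sections of a Hermitian bundle put
$$\|(f_j)\|_{X_p}=\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p .$$
A family of operators is \emph{$R$-bounded} on $L^p$ if
$\|(U_jf_j)\|_{X_p}\le C\|(f_j)\|_{X_p}$ for all choices of $U_j$ from the family.
The least such $C$ is its \emph{$R$-bound}. This is equivalent to the definition
by Rademacher sums. The property is preserved by sums, products and integration
against finite measures, and it passes to the adjoints on $L^{p'}$.

\subsection{The $H^\infty$-functional calculus}
Let $\Sigma_\vartheta^+=\{z\ne0:|\arg z|<\vartheta\}$ and
$\Sigma_\vartheta^\pm=\Sigma_\vartheta^+\cup-\Sigma_\vartheta^+$. By $H_0^\infty$ we denote the
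holomorphic functions with
$|\psi(z)|\lesssim\min(|z|,|z|^{-1})^\epsilon$ for some $\epsilon>0$.

A bisectorial operator $A$ in $L^2$ is \emph{$R$-bisectorial in $L^p$} if
$\{(I+itA)^{-1}:t\in\mathbb R\}$ is $R$-bounded on $L^p$. By Taylor expansion, the
operators $z(z-A)^{-1}$ are then $R$-bounded for $z$ outside some bisector. We
say that $A$ has a \emph{bounded $H^\infty$-calculus in $L^p$} if, for some
$\vartheta<\frac12\pi$,
$$\|\psi(A)f\|_p\le C\|\psi\|_\infty\|f\|_p,\qquad \psi\in H_0^\infty(\Sigma_\vartheta^\pm).$$
If this holds both in $L^2$ and in $L^p$, then by the convergence lemma it
extends to all bounded holomorphic $\psi$, with $\psi(0):=0$.

We also use the following result of McIntosh \cite{McI}. If $A$ is associated
with a closed sectorial form of angle $\omega<\frac12\pi$ in a Hilbert space, then
\begin{equation}\label{eq:McI}
\int_0^\infty\|(tA)^{1/2}(I+tA)^{-1}f\|^2\,\frac{\dd t}t\le C_\omega\|f\|^2 .
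\end{equation}

\section{The Witten Laplacian}\label{sec:Witten}

As in \cite{NV}, the sections of $\Lambda TM=\bigoplus_k\Lambda^kTM$ are the
differential forms. The symbols $\dd$ and $\delta$ denote the closures in
$L^2(\Lambda TM,m)$. By completeness they are adjoint to each other, and their
domains are the maximal distributional ones. The operator $L$ is self-adjoint,
its bounded functions commute with $\dd$ and $\delta$, and
$\|L^{1/2}f\|_2^2=\|\dd f\|_2^2+\|\delta f\|_2^2$.

\subsection{The main hypothesis}
On $k$-forms we have $L=\nabla^*\nabla+Q_k$, where the adjoint refers to $m$ and
$Q_k$ is a field of symmetric endomorphisms, the \emph{Bakry--Emery Ricci
curvature on $k$-forms}. In particular $Q_1=\mathrm{Ric}-\nabla^2\log\rho$.

\begin{hypothesis}[Non-negative curvature]\label{hyp}
We have $Q_k\ge0$ for $k=1,\dots,n$.
\end{hypothesis}

\subsection{The heat semigroup}
Let $T_t=e^{-tL}$. Its restriction to functions is denoted by $P_t$; it has a
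smooth, positive, symmetric kernel $p_t$ with respect to $m$. If $Q_k\ge0$, then
$|T_tf|\le P_t|f|$ for $k$-forms $f$ (see \cite{Bakry,NV}). In that case
$$T_tf(x)=\int_MK_t(x,y)f(y)\,p_t(x,y)\,m(\dd y),$$
where the $K_t(x,y)$ are contractions between the fibres and
$K_t(x,y)^*=K_t(y,x)$.

If $Q_1\ge0$, then $P_t1=1$, and for bounded measurable $f$ we have
\begin{equation}\label{eq:BE}
|\nabla P_{2t}f|\le P_t|\nabla P_tf|,\qquad 2t|\nabla P_tf|^2\le P_t|f|^2-|P_tf|^2
\end{equation}
(see \cite[Chapters 3 and 4]{BGL}). Moreover, Wang's Harnack inequality
\cite{Wang} holds: for $f\ge0$ and $r>1$,
\begin{equation}\label{eq:Wang}
P_tf(x')\le(P_tf^r(x))^{1/r}\exp\Big(\frac{\dist(x,x')^2}{4(r-1)t}\Big).
\end{equation}
By Stein's maximal theorem \cite{Stein}, $f\mapsto\sup_tP_t|f|$ is bounded on
$L^p$ for $1<p<\infty$. Interpolation and duality then give, for arbitrary times
$s_j>0$,
\begin{equation}\label{eq:Stein}
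\|(P_{s_j}f_j)\|_{L^p(\ell^r)}\lesssim_{p,r}\|(f_j)\|_{L^p(\ell^r)},\qquad 1<p,r<\infty .
\end{equation}

The first assertion below is \cite[Theorem 4.4]{NV}. The other two are standard
consequences \cite{HNVW,KW} of the bounded $H^\infty$-calculus of angle less than
$\frac12\pi$ obtained in \cite[Theorem 3.12]{NV}.

\begin{proposition}[The unperturbed operator]\label{prop:NV}
Let Hypothesis \ref{hyp} hold and let $1<p<\infty$. There is an angle
$\vartheta_p<\frac12\pi$ such that:
\begin{enumerate}
\item[\rm(1)] $\dd L^{-1/2}$ and $\delta L^{-1/2}$, taken to be zero on the kernel of
$L$, are bounded on $L^p$;
\item[\rm(2)] the operators $\varphi(L)$, where $\varphi$ is holomorphic on
$\Sigma^+_{\vartheta_p}$, continuous at $0$ and bounded by $1$, form an $R$-bounded
family on $L^p$;
\item[\rm(3)] for $\psi\in H^\infty_0(\Sigma^+_{\vartheta_p})$ we have
$\|(\psi(t_jL)f)\|_{X_p}\lesssim\|f\|_p$ and
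$\|\sum_j\psi(t_jL)f_j\|_p\lesssim\|(f_j)\|_{X_p}$.
\end{enumerate}
\end{proposition}

\subsection{Accretive coefficients}
A \emph{coefficient} is a bounded measurable field $B$ of endomorphisms of
$\Lambda TM$ with $\re\inp{B\xi}\xi\ge\kappa|\xi|^2$ for some $\kappa>0$. Its
numerical range lies in a sector of angle $\omega<\frac12\pi$. The fields $B^*$ and
$B^{-1}$ are coefficients as well.

Let $\Gamma$ be one of the operators $\dd$, $\delta$, and let
$L_B=\Gamma^*B\Gamma$ be the operator associated with the form
$\inp{B\Gamma u}{\Gamma w}$ on $\D(\Gamma)$. Let $A$ be a coefficient, or a number
$e^{i\sigma}$ with $|\sigma|<\pi-\omega$. By the Lax--Milgram lemma, for
$f,F\in L^2$ the equation
\begin{equation}\label{eq:LM}
Au+t\,\Gamma^*B\Gamma u=f+\sqrt t\,\Gamma^*F
\end{equation}
has a unique weak solution $u\in\D(\Gamma)$, and the operators
$$\mathscr S_t^{A,B}:(f,F)\mapsto(u,\sqrt t\,\Gamma u),\qquad t>0,$$
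are uniformly bounded on $L^2\oplus L^2$. Expressions such as
$(A+tL_B)^{-1}\Gamma^*$ are understood in this sense. Our main object is
$$S_t=\sqrt t\,(I+tL_B)^{-1}\Gamma^* .$$

\section{The quadratic estimate in $L^2$}\label{sec:L2}

In this section we assume one of the following:
\begin{itemize}
\item $E=\Lambda TM$ and Hypothesis \ref{hyp} holds;
\item $E=\Lambda^1TM$, $Q_1\ge0$, $\Gamma=\dd$, and $B$ preserves degrees and is the
identity in degrees other than $1$.
\end{itemize}
Let $N$ be the rank of $E$. Implicit constants depend only on $\kappa$ and
$\|B\|_\infty$, unless indicated otherwise.

\begin{theorem}[Quadratic estimate in $L^2$]\label{thm:L2}
For all $F\in L^2(E)$ we have $\sum_j\|S_{t_j}F\|_2^2\lesssim nN\|F\|_2^2$.
\end{theorem}

\subsection{A monotone family of matrices}
Let $\mathscr D$ be the space of all $e\in L^2(E)$ for which
$$\partial e:=(\Gamma e,\Gamma^*Be)$$
belongs to $L^2$. For a smooth bounded function $\eta$ with bounded gradient, and
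an orthonormal frame $(Y_a)$ at a point, we have
\begin{equation}\label{eq:Leibniz}
\partial(\eta e)=\eta\,\partial e+\sum_{a=1}^n(Y_a\eta)\,\sigma_ae,\qquad\|\sigma_a\|\lesssim1 .
\end{equation}
By completeness, the subspace $\mathscr D_c$ of compactly supported elements is
dense in $\mathscr D$ for the graph norm. Write $K_j=K_{t_j}$ and
$\nu_j^y(\dd x)=p_{t_j}(y,x)\,m(\dd x)$. For $y\in M$ and $e\in\mathscr D_c$ define
$$\|e\|_{j,y}^2=\int\big(|e|^2+t_j|\partial e|^2\big)\ud\nu_j^y,\qquad
\ell_{j,y}e=T_{t_j}e(y).$$
The map $\ell_{j,y}$ extends to a contraction from the Hilbert space completion
of $(\mathscr D_c,\|\cdot\|_{j,y})$ into $E_y$. Put
$$J_j(y)=\ell_{j,y}\ell_{j,y}^*,\qquad\text{so that }0\le J_j(y)\le I .$$
For $\xi\in E_y$ we have
\begin{equation}\label{eq:Phi}
\Phi_{j,y}(\xi,e):=2\re\inp\xi{\ell_{j,y}e}-\|e\|_{j,y}^2
=\inp{J_j(y)\xi}\xi-\|e-\ell^*_{j,y}\xi\|_{j,y}^2 .
\end{equation}
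Thus $\inp{J_j(y)\xi}\xi=\sup_{e\in\mathscr D_c}\Phi_{j,y}(\xi,e)$ is lower
semicontinuous in $(y,\xi)$. Hence $J_j$ and the last term of \eqref{eq:Phi} are
Borel measurable. Finally let
$$h_j=\tr(J_j+J_j^2)\in[0,2N],\qquad\mu_j=P_{t_j}h_j-h_{j+1}.$$

\begin{lemma}[Monotonicity]\label{lem:mono}
For all $z\in M$, $\zeta\in E_z$ and $e\in\mathscr D_c$,
\begin{gather}
\begin{split}
\int\|e-\ell_{j,y}^*K_j(y,z)\zeta\|_{j,y}^2\,\nu_j^z(\dd y)+t_j\int|\partial e|^2\ud\nu_{j+1}^z\qquad\\
\le\mu_j(z)|\zeta|^2+\|e-\ell^*_{j+1,z}\zeta\|^2_{j+1,z},
\end{split}\label{eq:mono1}\\
\int\|J_j(y)K_j(y,z)-K_j(y,z)J_{j+1}(z)\|_{\rm HS}^2\,\nu_j^z(\dd y)\le\mu_j(z).\label{eq:mono2}
\end{gather}
\end{lemma}

\begin{proof}
Since $t_{j+1}=2t_j$, the semigroup laws for $T_t$ and $P_t$ give
$$\Phi_{j+1,z}(\zeta,e)=\int\Phi_{j,y}(K_j(y,z)\zeta,e)\,\nu_j^z(\dd y)
-t_j\int|\partial e|^2\ud\nu_{j+1}^z .$$
Put $J'=J_{j+1}(z)$ and $\bar J=\int K_j(z,y)J_j(y)K_j(y,z)\,\nu_j^z(\dd y)$.
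Inserting \eqref{eq:Phi} on both sides, we find that the left-hand side of
\eqref{eq:mono1} equals
$$\inp{(\bar J-J')\zeta}\zeta+\|e-\ell^*_{j+1,z}\zeta\|^2_{j+1,z}.$$
The last term can be made arbitrarily small, so $\bar J\ge J'$. As the $K_j$ are
contractions,
$$\|\bar J-J'\|\le\tr(\bar J-J')\le P_{t_j}(\tr J_j)(z)-\tr J'.$$
Expanding the square and using $\tr((\bar J-J')J')\ge0$, we bound the left-hand
side of \eqref{eq:mono2} by
$$P_{t_j}(\tr J_j^2)(z)+\tr J'^2-2\tr(\bar JJ')\le P_{t_j}(\tr J_j^2)(z)-\tr J'^2 .$$
The right-hand sides of the last two displays are therefore non-negative, and
their sum is $\mu_j(z)$.
\end{proof}

For a sequence $w=(w_j)$ in $L^2(E)$ put
$$\mathscr V_j(w)^2=\iint|K_j(y,z)w_{j+1}(z)-w_j(y)|^2\,\nu_j^z(\dd y)\,m(\dd z).$$
Averaging over $z$ for fixed $y$ shows that
$\|T_{t_j}w_{j+1}-w_j\|_2\le\mathscr V_j(w)$.

\begin{lemma}[Carleson embedding]\label{lem:Carleson}
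Let $v\in L^2(E)$ and $v_j=T_{t_j}v$. Then
$$\sum_j\int\mu_j|v_{j+1}|^2\ud m\le8N\|v\|_2^2 .$$
If $\phi$ is a Lipschitz function on $[0,1]$ and $w_j=\phi(J_j)v_j$, then
$\sum_j\mathscr V_j(w)^2\lesssim_\phi N\|v\|_2^2$.
\end{lemma}

\begin{proof}
We use a Bellman function as in \cite{NT}. Let $f_j=P_{t_j}|v|\ge|v_j|$ and
$g_j=4N-h_j\in[2N,4N]$. Then $P_{t_j}g_j=g_{j+1}-\mu_j$, and the Cauchy--Schwarz
inequality gives
$$P_{t_j}\Big(\frac{f_j^2}{g_j}\Big)\ge\frac{f_{j+1}^2}{g_{j+1}-\mu_j}
\ge\frac{f_{j+1}^2}{g_{j+1}}+\frac{\mu_jf_{j+1}^2}{16N^2}.$$
Integrating and summing over $j$ proves the first assertion.

For Hermitian $J,J'$ and any matrix $K$, one sees in eigenbases that
$$\|\phi(J)K-K\phi(J')\|_{\rm HS}\le\mathrm{Lip}(\phi)\|JK-KJ'\|_{\rm HS}.$$
Together with \eqref{eq:mono2} this gives
$$\mathscr V_j(w)^2\lesssim_\phi\int\mu_j|v_{j+1}|^2\ud m+\mathscr V_j((v_i)_i)^2 .$$
The last term is at most
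$\|v_{j+1}\|_2^2+\|v_j\|_2^2-2\re\inp{T_{t_j}v_{j+1}}{v_j}=\|v_j\|_2^2-\|v_{j+1}\|_2^2$,
which telescopes.
\end{proof}

The matrices $J_j$ need not be invertible. The next lemma, where accretivity
enters, shows that the heat flow damps the directions in which they are small.

\begin{lemma}[Non-degeneracy]\label{lem:nondeg}
There is a $c\in(0,1)$, depending only on $\kappa$ and $\|B\|_\infty$, such that
every $r\in L^2(E)$ with $\inp{J_{j+1}r}r\le c\|r\|_2^2$ satisfies
$\|T_{t_j}r\|_2\le\frac12\|r\|_2$.
\end{lemma}

\begin{proof}
Let $t=t_{j+1}$ and $\|r\|_2=1$. For $e\in\mathscr D_c$, and by density for
$e\in\mathscr D$,
\begin{equation}\label{eq:test}
|\inp{T_tr}e|=\Big|\int\inp{\ell^*_{j+1,y}r(y)}e_{j+1,y}\,m(\dd y)\Big|
\le\sqrt c\,\big(\|e\|_2^2+t\|\partial e\|_2^2\big)^{1/2}.
\end{equation}
Let $0<\epsilon<1$ and $\tau=\epsilon t$, and put
$$w=T_\tau r,\qquad\chi=-\tau(I+\tau L_B)^{-1}\Gamma^*Bw,\qquad e=w+\Gamma\chi .$$
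By the bounds for \eqref{eq:LM}, $\|\chi\|_2\lesssim\sqrt\tau$ and
$\|e\|_2\lesssim1$. Moreover $\partial e=(\Gamma w,-\chi/\tau)$, so
$\|\partial e\|_2\lesssim\tau^{-1/2}$. On the other hand, by the spectral theorem,
$$\inp{T_tr}e=\inp{T_{t+\tau}r}r+\inp{\Gamma^*T_tr}\chi=\|T_{t_j}r\|_2^2+O(\sqrt\epsilon).$$
Thus \eqref{eq:test} gives $\|T_{t_j}r\|_2^2\lesssim\sqrt\epsilon+\sqrt{c/\epsilon}$.
Choose first $\epsilon$ and then $c$ sufficiently small.
\end{proof}

\subsection{Approximate solutions}

\begin{proposition}[Approximation at all scales]\label{prop:approx}
For every $v\in L^2(E)$ there exist $e_j\in\mathscr D_c$ and $b_j\ge0$ such that
$$\sum_j\big(b_j^2+t_j\|\partial e_j\|_2^2\big)\lesssim nN\|v\|_2^2$$
and, for all $f\in L^2(E)\cap\D(L^{1/2})$,
\begin{equation}\label{eq:weak}
|\inp{v-e_j}f|\le b_j\big(\|f\|_2+\sqrt{t_j}\,\|L^{1/2}f\|_2\big).
\end{equation}
\end{proposition}

\begin{proof}
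We may assume that $\|v\|_2=1$. Let $v_j=T_{t_j}v$.

\smallskip
\emph{Step 1} -- With $c$ as in Lemma \ref{lem:nondeg}, put
$$\xi_j=\max(J_j,c)^{-1}v_j,\qquad r_j=v_j-J_j\xi_j=(I-J_j/c)_+v_j .$$
Then $\inp{J_jr_j}{r_j}\le c\|r_j\|_2^2$, and therefore
$$\|r_j\|_2\le\mathscr V_j(r)+\|T_{t_j}r_{j+1}\|_2\le\mathscr V_j(r)+\tfrac12\|r_{j+1}\|_2 .$$
Since $\|r_j\|_2\le1$, iteration gives
$\|r_j\|_2\le\sum_{i\ge0}2^{-i}\mathscr V_{j+i}(r)$. By Lemma \ref{lem:Carleson},
\begin{equation}\label{eq:sum1}
\sum_j\Big(\|r_j\|_2^2+\mathscr V_j(\xi)^2+\int\mu_j|\xi_{j+1}|^2\ud m\Big)\lesssim N .
\end{equation}

\smallskip
\emph{Step 2} -- There are Borel maps $F_j:M\to\mathscr D_c$, each taking finitely
many values, with
\begin{equation}\label{eq:select}
\int\|F_j(y)-\ell_{j,y}^*\xi_j(y)\|_{j,y}^2\,m(\dd y)\le4^{-|j|}.
\end{equation}
Indeed, the elements of $\mathscr D$ supported in a fixed ball form a separable
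space, so $\mathscr D_c$ contains a sequence, starting with $0$, which is dense
for every norm $\|\cdot\|_{j,y}$. For each $y$ choose the first best approximation
to $\ell_{j,y}^*\xi_j(y)$ among the first $l$ terms. The error is at most
$|\xi_j(y)|$ and tends to $0$ as $l\to\infty$, so dominated convergence applies.

Write $F_j(y,x)$ for the value of the section $F_j(y)$ at $x$, and define
$$e_j(x)=\int F_j(y,x)\,\nu_j^x(\dd y),\qquad\tilde r_j(y)=v_j(y)-\ell_{j,y}F_j(y).$$
The section $e_j$ is a finite sum of elements of $\mathscr D_c$ multiplied by
functions of the form $P_{t_j}\mathbf 1_Z$, so $e_j\in\mathscr D_c$. Also
$\|\tilde r_j\|_2\le\|r_j\|_2+2^{-|j|}$.

Give $M^3$ the measure $\pi_j=p_{t_j}(z,y)p_{t_j}(y,x)\,m(\dd z)m(\dd y)m(\dd x)$
and put
\begin{gather*}
\Delta_j(z,y,x)=F_{j+1}(z,x)-F_j(y,x),\qquad a_j=\|\Delta_j\|_{L^2(\pi_j)},\\
\alpha_j^2=t_j\iint|\partial F_{j+1}(z)|^2\ud\nu_{j+1}^z\,m(\dd z).
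\end{gather*}
The norm $\|F_{j+1}(z)-F_j(y)\|_{j,y}$ is at most
\begin{multline*}
\|F_{j+1}(z)-\ell^*_{j,y}K_j(y,z)\xi_{j+1}(z)\|_{j,y}\\
+|K_j(y,z)\xi_{j+1}(z)-\xi_j(y)|+\|\ell^*_{j,y}\xi_j(y)-F_j(y)\|_{j,y}.
\end{multline*}
We apply \eqref{eq:mono1} with $e=F_{j+1}(z)$ and $\zeta=\xi_{j+1}(z)$, integrate
over $z$, and use \eqref{eq:sum1} and \eqref{eq:select}. This yields
\begin{equation}\label{eq:sum2}
\sum_j\big(a_j^2+\alpha_j^2+\|\tilde r_j\|_2^2\big)\lesssim N .
\end{equation}

\smallskip
\emph{Step 3} -- Fix $x$ and let $u(z)=F_{j+1}(z,x)$, a simple function with values
in the fixed space $E_x$. By \eqref{eq:Leibniz},
$$|\partial e_{j+1}(x)|\lesssim\int|\partial F_{j+1}(z)|(x)\,\nu^x_{j+1}(\dd z)
+\sqrt n\,|\nabla P_{2t_j}u|(x).$$
Apply \eqref{eq:BE} to the components of $u$. Since a variance is at most the mean
square distance to any constant,
$$2t_j|\nabla P_{2t_j}u|^2(x)\le\iint|u(z)-F_j(y,x)|^2\,\nu_j^y(\dd z)\,\nu_j^x(\dd y).$$
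Integration over $x$ gives
$t_j\|\partial e_{j+1}\|_2^2\lesssim\alpha_j^2+na_j^2$. By \eqref{eq:sum2} this is
the required bound for $\partial e_j$.

\smallskip
\emph{Step 4} -- Let $G(z,y,x)=K_j(x,y)K_j(y,z)f(z)$. Then
$$\int|f(x)-G|^2\ud\pi_j\le2\|f\|_2^2-2\inp{T_{2t_j}f}f\le4t_j\|L^{1/2}f\|_2^2 .$$
From the definitions and the semigroup law,
\begin{gather*}
\int\inp{\Delta_j}{f(x)}\ud\pi_j=\inp{e_{j+1}-e_j}f,\\
\int\inp{\Delta_j}G\ud\pi_j=\inp{v_{j+1}-\tilde r_{j+1}}f-\inp{v_j-\tilde r_j}{T_{t_j}f}.
\end{gather*}
In the second identity the terms containing $v$ cancel. Hence
$\tilde e_j=e_j+\tilde r_j$ satisfies
\begin{align*}
|\inp{\tilde e_{j+1}-\tilde e_j}f|
&=\Big|\int\inp{\Delta_j}{f(x)-G}\ud\pi_j+\inp{\tilde r_j}{T_{t_j}f-f}\Big|\\
&\le\sqrt{t_j}\,(2a_j+\|\tilde r_j\|_2)\|L^{1/2}f\|_2 .
\end{align*}
In the same way,
$$\inp{\tilde e_j-v_j}f=\iint\inp{F_j(y,x)}{f(x)-K_j(x,y)f(y)}\,\nu_j^y(\dd x)\,m(\dd y)$$
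is $O(\sqrt{t_j}\,\|L^{1/2}f\|_2)$, because $\int\|F_j(y)\|_{j,y}^2\,m(\dd y)\lesssim1$.
So $\inp{\tilde e_j}f\to\inp vf$ as $j\to-\infty$. Summing the increments, we obtain
\eqref{eq:weak} with
$$b_j=\|\tilde r_j\|_2+\sum_{i<j}2^{(i-j)/2}(2a_i+\|\tilde r_i\|_2),$$
and $\sum_jb_j^2\lesssim N$ by \eqref{eq:sum2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L2}]
By the Lax--Milgram lemma there is a $v\in\overline{\Ran(\Gamma)}\cap L^2(E)$ with
$\Gamma^*(F-Bv)=0$ and $\|v\|_2\lesssim\|F\|_2$. Then $S_tF=S_tBv$ and $\Gamma v=0$.
Take $e_j$ and $b_j$ from Proposition \ref{prop:approx}. Fix $j$, and put $t=t_j$
and $w=(I+tL)^{-1}(v-e_j)$. Choosing $f=w$ in \eqref{eq:weak} gives
$\|w\|_2+\sqrt t\,\|L^{1/2}w\|_2\lesssim b_j$. We have
$$v=e_j+w+t\Gamma\Gamma^*w+t\Gamma^*\Gamma w,\qquad
t\Gamma^*\Gamma w=-t\Gamma^*(I+tL)^{-1}\Gamma e_j .$$
We apply $S_tB$ to the four terms. For the first,
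$\|S_tBe_j\|_2\le\sqrt t\,\|\Gamma^*Be_j\|_2$. The second and fourth have norms
$\lesssim b_j$ and $\lesssim\sqrt t\,\|\Gamma e_j\|_2$, and $S_tB$ is uniformly
bounded. For the third we use the identity
$$S_tB\Gamma\chi=t^{-1/2}\big(I-(I+tL_B)^{-1}\big)\chi,\qquad\chi\in\D(\Gamma),$$
with $\chi=t\Gamma^*w$. Altogether
$\|S_{t_j}F\|_2\lesssim b_j+\sqrt{t_j}\,\|\partial e_j\|_2$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Kato}]
Extend $B$ by the identity to the other degrees, take $E=\Lambda^1TM$, and let
$u\in W^{1,2}(M,m)$. Theorem \ref{thm:L2} with $F=B\dd u$, averaged over
$\theta\in[1,2]$, gives
$$\int_0^\infty\|\sqrt t\,L_B(I+tL_B)^{-1}u\|_2^2\,\frac{\dd t}t\lesssim n^2\|\dd u\|_2^2 .$$
For functions $f\in\D(L_{B^*})$ we have
$$\inp u{L_{B^*}^{1/2}f}=\int_0^\infty
\inp{\sqrt t\,L_B(I+tL_B)^{-1}u}{(tL_{B^*})^{1/2}(I+tL_{B^*})^{-1}f}\,\frac{\dd t}t .$$
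By \eqref{eq:McI} it follows that $u\in\D(L_B^{1/2})$ and
$\|L_B^{1/2}u\|_2\lesssim n\|\dd u\|_2$. The same is true for $B^*$. For
$u\in\D(L_B)$ we deduce that
$$\kappa\|\dd u\|_2^2\le\re\inp{L_B^{1/2}u}{L_{B^*}^{1/2}u}\lesssim n\|L_B^{1/2}u\|_2\|\dd u\|_2 .$$
Since $\D(L_B)$ is a core for $L_B^{1/2}$, this gives the reverse inclusion and
estimate.
\end{proof}

\section{The quadratic estimate in $L^p$}\label{sec:Lp}

From now on Hypothesis \ref{hyp} is assumed and $E=\Lambda TM$. Constants may
depend on $p$ and $(M,g,\rho)$. They depend on $B$ only through $\kappa$,
$\|B\|_\infty$ and the angle and $R$-bound in the following definition.

\begin{definition}[Admissible pairs]
The pair $(p,B)$ is \emph{admissible} if there is a $\gamma>\frac12\pi$ such that,
for $\Gamma\in\{\dd,\delta\}$ and $C\in\{B,B^*,B^{-1},(B^*)^{-1}\}$, the operators
$\mathscr S_t^{A,C}$ with $t>0$ and $A\in\{C\}\cup\{e^{i\sigma}:|\sigma|\le\gamma\}$
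are well defined and form an $R$-bounded family on $L^p\oplus L^p$.
\end{definition}

Taking adjoints shows that $(p',B)$ is then admissible too. The next lemma is
Meyers' perturbation argument \cite{Meyers}.

\begin{lemma}\label{lem:adm}
For suitable $\varepsilon_B,\varepsilon_p>0$, the pair $(p,B)$ is admissible in both
cases of Theorem \ref{thm:main}, with uniform bounds in case {\rm(ii)}.
\end{lemma}

\begin{proof}
Let $z=e^{i\sigma}$, $|\sigma|\le\gamma<\pi-\vartheta_p$. The entries of
$\mathscr S_t^{z,I}$ are
\begin{gather*}
z^{-1}\big(I-t\Gamma^*\Gamma(z+tL)^{-1}\big),\qquad\sqrt t\,\Gamma^*(z+tL)^{-1},\\
\sqrt t\,\Gamma(z+tL)^{-1},\qquad t\Gamma\Gamma^*(z+tL)^{-1}.
\end{gather*}
They are $R$-bounded on $L^p$ by Proposition \ref{prop:NV}(1),(2). Write
$\mathbf C=\mathrm{diag}(A,C)$ and $\mathscr S_t^{\mathbf C}=\mathscr S_t^{A,C}$. From
\eqref{eq:LM} we obtain
$$\mathscr S_t^{\mathbf C}=\mathscr S_t^{\mathbf C_0}+\mathscr S_t^{\mathbf C_0}(\mathbf C_0-\mathbf C)\mathscr S_t^{\mathbf C}.$$
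In case (ii) we take $\mathbf C_0=\mathrm{diag}(z,I)$, or $\mathbf C_0=I$ if $A=C$, and
sum the Neumann series.

In case (i), fix $\frac12\pi<\gamma<\pi-\omega$. The numerical range of each
$\mathbf C$ lies in a compact subset of an open half-plane bounded by a line
through the origin. Hence $\|I-\lambda\mathbf C\|_\infty\le k<1$ for some
$\lambda\in\mathbb C$, where $k$ is uniform and $|\lambda|\eqsim1$. The operators
$\mathscr S_t^I$ are orthogonal projections in $L^2\oplus L^2$. By interpolation,
their $R$-bound on $L^p$ is less than $1/k$ for $p$ near $2$. The Neumann series
for $\mathscr S_t^{\lambda\mathbf C}=\lambda^{-1}\mathscr S_t^{\mathbf C}$ with
$\mathbf C_0=I$ then converges in $R$-bound.
\end{proof}

\subsection{Extrapolation without doubling}
Let $\mathscr K$ be a Hilbert space. A sequence of operators
$Z_j:L^2(E\otimes\mathscr K)\to L^2(E)$ is called \emph{Gaussian} if, for some
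$C,c>0$ and all Borel sets $U,V$,
$$\|\mathbf 1_UZ_j\mathbf 1_V\|\le C\exp(-c\dist(U,V)^2/t_j).$$
Products of Gaussian sequences are Gaussian. Splitting $f$ along the sets
$\{i\le\dist(\cdot,U)^2/t_j<i+1\}$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:off}
\|\mathbf 1_UZ_jf\|_2^2\lesssim\int|f|^2\exp(-c\dist(\cdot,U)^2/t_j)\ud m .
\end{equation}
The level set decomposition in the following proof goes back to \cite{CWW}.

\begin{proposition}[Extrapolation]\label{prop:extra}
Let $(Z_j)$ be Gaussian with $\sum_j\|Z_jf\|_2^2\lesssim\|f\|_2^2$, and let
$2<q<\infty$. There is an $s\ge1$, depending only on $q$ and $c$, such that
$$\|(T_{st_j}Z_jf)\|_{X_q}\lesssim\|f\|_q,\qquad f\in L^2\cap L^q .$$
\end{proposition}

\begin{proof}
Let $a=(q/2)'$. Since $|T_th|^2\le P_t|h|^2$, by duality it suffices to show that,
for $0\le w\in C_c^\infty(M)$ and $W_j=P_{st_j}w$,
\begin{equation}\label{eq:weighted}
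\sum_j\int|Z_jf|^2W_j\ud m\lesssim\|f\|_q^2\|w\|_a .
\end{equation}
Fix $1<r<\min(2,a)$, and choose $s\ge1$ so large that
$\eta:=1/(2(r-1)s)<c/2$. With $\tau_j=st_j/2$ define
$$g_j=\sqrt{t_j}\,|\nabla P_{\tau_j}w|,\qquad\beta_j=(P_{\tau_j}g_j^r)^{1/r},\qquad
\tilde w=\sup_{t>0}P_tw+\Big(\sum_j\beta_j^2\Big)^{1/2}.$$
Proposition \ref{prop:NV}(1),(3) gives $\|(g_j)\|_{X_a}\lesssim\|w\|_a$. By
\eqref{eq:Stein} in $L^{a/r}(\ell^{2/r})$ and the maximal theorem,
$\|\tilde w\|_a\lesssim\|w\|_a$. By \eqref{eq:BE} and \eqref{eq:Wang},
\begin{equation}\label{eq:gradH}
\sqrt{t_j}\,|\nabla W_j|(x')\le\beta_j(x)\exp(\eta\dist(x,x')^2/t_j),\qquad x,x'\in M .
\end{equation}

For $\lambda>0$ let $U_j=\{W_j>\lambda\}$ and $\Omega=\{\tilde w>\lambda/2\}$.
Suppose that $U_j$ is non-empty and $x\notin\Omega$, and put
$R=\dist(x,U_j)/\sqrt{t_j}$. Then $W_j(x)\le\lambda/2$. Integrating
\eqref{eq:gradH} along a shortest geodesic from $x$ to $\overline{U_j}$ gives
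$\lambda/2\le R\,e^{\eta R^2}\beta_j(x)$. As $2\eta<c$, it follows that
$$e^{-cR^2}\lesssim\beta_j(x)^2/\lambda^2 .$$
We now apply the assumed $L^2$-estimate to $\mathbf 1_\Omega f$, and
\eqref{eq:off} to $\mathbf 1_{M\setminus\Omega}f$. The result is
$$\sum_j\int_{\{W_j>\lambda\}}|Z_jf|^2\ud m\lesssim\int_{\{\tilde w>\lambda/2\}}|f|^2\ud m
+\int_{\{\tilde w\le\lambda/2\}}|f|^2\,\frac{\tilde w^2}{\lambda^2}\ud m .$$
Integration over $\lambda\in(0,\infty)$ bounds the left-hand side of
\eqref{eq:weighted} by a multiple of $\int|f|^2\tilde w\ud m$. H\"older's
inequality completes the proof.
\end{proof}

\subsection{The square function estimate}
Put $\Theta_t=\sqrt t\,e^{-tL_B}\Gamma^*$. Since $\Theta_t=(I+tL_B)e^{-tL_B}S_t$,
Theorem \ref{thm:L2} gives
\begin{equation}\label{eq:Theta2}
\sum_j\|\Theta_{t_j}F\|_2^2\lesssim\|F\|_2^2 .
\end{equation}

The sequences $(\Theta_{t_j})$ and $(\Theta_{t_j}^*)$ are Gaussian. This is the
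usual Davies--Gaffney estimate (cf.\ \cite{Auscher}). Indeed, for a bounded real
function $\phi$ with Lipschitz constant $\alpha$, the form of
$e^\phi L_Be^{-\phi}+C\alpha^2$ is sectorial, uniformly in $\phi$, and its real part
dominates $\frac12\kappa\|\Gamma u\|_2^2$. Hence
$\|e^\phi\sqrt t\,\Gamma e^{-tL_B}e^{-\phi}\|\lesssim e^{C'\alpha^2t}$, and one optimises
over $\phi$. The same argument applies to $B^*$ and to
$\sqrt t\,\Gamma^*T_t=\sqrt t\,\Gamma^*e^{-t\Gamma\Gamma^*}$.

If $(p,B)$ is admissible, then the families
\begin{equation}\label{eq:families}
\Theta_t,\qquad\sqrt t\,\Gamma e^{-tL_B},\qquad tL_Be^{-tL_B},\qquad t>0,
\end{equation}
and their analogues for $B^*$ are $R$-bounded on $L^p$ and $L^{p'}$. To see this,
write $e^{-tL_B}=\frac1{2\pi i}\int e^z(z+tL_B)^{-1}\ud z$, with the integral taken
over the boundary of $\{|z|>1,\ |\arg z|<\gamma\}$.

\begin{theorem}[Quadratic estimate in $L^p$]\label{thm:Lp}
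If $(p,B)$ is admissible, then $\|(S_{t_j}F)\|_{X_p}\lesssim\|F\|_p$ for all
$F\in L^2\cap L^p$.
\end{theorem}

\begin{proof}
We have $S_t=\int_0^\infty e^{-\sigma}\sigma^{-1/2}\Theta_{\sigma t}\ud\sigma$, and
$\theta$ is arbitrary. It therefore suffices to prove the estimate for
$\Theta_{t_j}$. The case $p=2$ is \eqref{eq:Theta2}.

\smallskip
\emph{Step 1} -- Let $p>2$ and $f_j=\Theta_{t_j}F$. Proposition \ref{prop:extra}
provides an $s$ with $\|(T_{st_j}f_j)\|_{X_p}\lesssim\|F\|_p$. We have to remove the
factor $T_{st_j}$. Choose $\alpha>1$ with $\alpha\vartheta_p<\frac12\pi$. For
$\epsilon>0$, the functions
$$\varphi_\epsilon(z)=e^{sz-(\epsilon z)^\alpha},\qquad\psi(z)=z^{-1/2}(1-e^{-z^\alpha})$$
are bounded on $\Sigma^+_{\vartheta_p}$. The form $f_j\in\D(\Gamma)$ is orthogonal to
the kernel of $\Gamma$, so $\Gamma^*f_j=0$ and
$L^{1/2}f_j=\Gamma^*L^{-1/2}\Gamma f_j$. Consequently
$$f_j=\varphi_\epsilon(t_jL)T_{st_j}f_j+\sqrt\epsilon\,\psi(\epsilon t_jL)\,\Gamma^*L^{-1/2}\sqrt{t_j}\,\Gamma f_j .$$
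Moreover $\sqrt{t_j}\,\Gamma f_j=2\sqrt{t_{j-1}}\,\Gamma e^{-t_{j-1}L_B}f_{j-1}$.

By \eqref{eq:families} we have $\|f_j\|_p\lesssim\|F\|_p$, so
$\mathscr N_l=\|(f_j)_{|j|\le l}\|_{X_p}$ is finite. Proposition
\ref{prop:NV}(1),(2) and \eqref{eq:families} give
$$\mathscr N_l\le C_\epsilon\|F\|_p+C\sqrt\epsilon\,(\mathscr N_l+\|f_{-l-1}\|_p),$$
with $C$ independent of $\epsilon$. Take $C\sqrt\epsilon=\frac12$ and let
$l\to\infty$.

\smallskip
\emph{Step 2} -- Let $p<2$ and $q=p'$. By duality we must show that
$\|h\|_q\lesssim\|g\|_{X_q}$, where $g=(g_j)$ is a finitely supported sequence in
$L^2\cap L^q$ and
$$h=\sum_j\Theta_{t_j}^*g_j=\Gamma u,\qquad u=\sum_j\sqrt{t_j}\,e^{-t_jL_{B^*}}g_j .$$
Let $\mathbb P$ be the orthogonal projection onto $\overline{\Ran(\Gamma)}$. As
$t\to\infty$,
$$t\Gamma(I+tL_{B^*})^{-1}\Gamma^*\mathbb PB^*h=h-\Gamma(I+tL_{B^*})^{-1}u\longrightarrow h
\quad\text{in }L^2 .$$
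Admissibility and Fatou's lemma give $\|h\|_q\lesssim\|\mathbb PB^*h\|_q$.

For $s\ge1$ put $G_i=\sqrt{t_i}\,\Gamma^*T_{(s+1)t_i}B^*h$ and
$\psi(z)=z^{-1/2}(1-e^{-(s+1)z})$. Then
$$\Gamma L^{-1/2}\psi(t_iL)G_i=\mathbb P\,(T_{(s+1)t_i}-T_{(s+1)t_{i+1}})B^*h,$$
and these terms sum to $\mathbb PB^*h$. By Proposition \ref{prop:NV}(1),(3),
\begin{equation}\label{eq:hG}
\|h\|_q\lesssim_s\|(G_i)\|_{X_q}.
\end{equation}
Split $G_i=T_{st_i}(Z_ig+Z_i'g)$, where
\begin{align*}
Z_ig&=\sqrt{t_i}\,\Gamma^*T_{t_i}B^*\sum_{j\le i}\Theta^*_{t_j}g_j,\\
Z_i'g&=T_{t_i}\sum_{j>i}2^{(i-j)/2}\,t_jL_{B^*}e^{-t_jL_{B^*}}g_j .
\end{align*}
By \eqref{eq:families} and \eqref{eq:Stein}, the map $g\mapsto(Z_i'g)$ is bounded on
$X_2$ and on $X_q$. The map $g\mapsto(Z_ig+Z_i'g)=(\sqrt{t_i}\,\Gamma^*T_{t_i}B^*h)$ is
bounded on $X_2$, by \eqref{eq:Theta2} and the spectral theorem. Hence
$\sum_i\|Z_ig\|_2^2\lesssim\|g\|_{X_2}^2$.

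The operators $g\mapsto\sum_{j\le i}\Theta_{t_j}^*g_j$ are uniformly bounded from
$X_2$ to $L^2$ by \eqref{eq:Theta2}. They form a Gaussian sequence, because
$\sum_{j\le i}e^{-cd^2/t_j}\lesssim e^{-cd^2/t_i}$ for $d^2\ge t_i$. So $(Z_i)$ is
Gaussian, with $\mathscr K=\ell^2$, and it does not depend on $s$. Choosing $s$ as
in Proposition \ref{prop:extra}, we obtain $\|(G_i)\|_{X_q}\lesssim\|g\|_{X_q}$. In
view of \eqref{eq:hG} this finishes the proof.
\end{proof}

\section{The perturbed Hodge--Dirac operator}\label{sec:HD}

Let $\delta_B=B^{-1}\delta B$, and let $D_B=\dd+\delta_B$ with domain
$\D(\dd)\cap\D(\delta_B)$. By the abstract Hilbert space theory in
\cite[Sections 2 and 4]{AKM}, $D_B$ is bisectorial in $L^2$ and
$D_B^*=B^*D_{B^*}(B^*)^{-1}$. For $t>0$ put $\Psi_t=tD_B(I+t^2D_B^2)^{-1}$.

\begin{lemma}[The resolvent of $D_B$]\label{lem:res}
For $f\in L^2$ and $t>0$ let
$$u=t(B+t^2\delta B\dd)^{-1}\delta Bf,\qquad
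u'=tB^{-1}(B^{-1}+t^2\dd B^{-1}\delta)^{-1}\dd f .$$
Then $\Psi_tf=u+u'$ and $(I+t^2D_B^2)^{-1}f=f-t\dd u-t\delta_Bu'$.
\end{lemma}

\begin{proof}
The defining equations say that $u\in\D(\dd)$, $u'\in\D(\delta_B)$, and
$$u=t\delta_B(f-t\dd u),\qquad u'=t\dd(f-t\delta_Bu').$$
Let $w=f-t\dd u-t\delta_Bu'$. Since $\dd^2=\delta_B^2=0$, we get $t\delta_Bw=u$ and
$t\dd w=u'$, and also $\delta_Bu=\dd u'=0$. Thus $tD_Bw=u+u'$ and
$tD_B(u+u')=f-w$.
\end{proof}

\begin{theorem}[Bounded $H^\infty$-calculus for $D_B$]\label{thm:calc}
If $(p,B)$ is admissible, then $D_B$ is $R$-bisectorial and has a bounded
$H^\infty$-calculus in $L^p$.
\end{theorem}

\begin{proof}
The pairs $(u,t\dd u)$ and $(Bu',t\delta Bu')$ of Lemma \ref{lem:res} are given by
$\mathscr S_{t^2}^{B,B}(0,Bf)$ with $\Gamma=\dd$, and by
$\mathscr S_{t^2}^{B^{-1},B^{-1}}(0,f)$ with $\Gamma=\delta$. Since
$$(I\pm itD_B)^{-1}=(I+t^2D_B^2)^{-1}\mp i\Psi_t,$$
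the operator $D_B$ is $R$-bisectorial in $L^p$.

With $\Gamma=\dd$ we have
$$u=\big(I+(B+t^2L_B)^{-1}(I-B)\big)S_{t^2}Bf,$$
and the first factor is $R$-bounded. A corresponding formula holds for $Bu'$,
with $\Gamma=\delta$ and the coefficient $B^{-1}$. We apply Theorem \ref{thm:Lp} to
these two terms, and then repeat the argument for $(p',B^*)$. This gives
\begin{equation}\label{eq:sqD}
\|(\Psi_{\sqrt{t_j}}f)\|_{X_p}\lesssim\|f\|_p,\qquad
\|(\Psi^*_{\sqrt{t_j}}g)\|_{X_{p'}}\lesssim\|g\|_{p'} .
\end{equation}

Let $\vartheta<\frac12\pi$ exceed the angles of $R$-bisectoriality in $L^2$ and
$L^p$, and let $\psi\in H_0^\infty(\Sigma_\vartheta^\pm)$. The Dunford integral shows
that $\{\psi(D_B)\Psi_t^2:t>0\}$ has $R$-bound $\lesssim\|\psi\|_\infty$ on $L^p$. The
integral $c_0=\int_0^\infty(tz)^4(1+t^2z^2)^{-4}\,\frac{\dd t}t$ is a positive
constant on the bisector. Therefore
$$\inp{\psi(D_B)f}g=\frac1{2c_0}\int_1^2\sum_j
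\inp{\psi(D_B)\Psi^2_{\sqrt{t_j}}\Psi_{\sqrt{t_j}}f}{\Psi^*_{\sqrt{t_j}}g}\,\frac{\dd\theta}\theta .$$
By \eqref{eq:sqD}, the right-hand side is bounded by a multiple of
$\|\psi\|_\infty\|f\|_p\|g\|_{p'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Lemma \ref{lem:adm} and Theorem \ref{thm:calc}.
\end{proof}

Let $\tilde g$ be a measurable metric and $\tilde\rho$ a measurable density which
are uniformly comparable to $g$ and $\rho$. The inner product that they induce on
forms is $\inp{B\,\cdot}\cdot$ for a self-adjoint coefficient $B$. The
corresponding adjoint of $\dd$ is $\delta_B$, so their Hodge--Dirac operator is
$\tilde D=D_B$.

\begin{corollary}[Riesz transforms and their stability]\label{cor}
Let Hypothesis \ref{hyp} hold.
\begin{enumerate}
\item[\rm(1)] In both cases of Theorem \ref{thm:main} we have
$\|\sqrt{D_B^2}\,u\|_p\eqsim\|D_Bu\|_p$ for $u\in\D(D_B)$. In particular, if $B$
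preserves degrees and is the identity in degree $0$, then
$\|\sqrt{\delta B\dd}\,u\|_p\eqsim\|\dd u\|_p$ for $u\in W^{1,2}(M,m)$.
\item[\rm(2)] Let $1<p<\infty$. If
$\epsilon=\|\tilde g-g\|_\infty+\|\tilde\rho/\rho-1\|_\infty$ is small enough, then
$\tilde D$ has a bounded $H^\infty$-calculus in $L^p$ and
$$\|\sgn(\tilde D)-\sgn(D)\|_{L^p\to L^p}\lesssim\epsilon .$$
\end{enumerate}
\end{corollary}

\begin{proof}
The operator $\sgn(D_B)$ is bounded on $L^2$ and $L^p$ and interchanges $D_Bu$ and
$\sqrt{D_B^2}\,u$. This proves (1).

For (2) we argue as in \cite{AKM}. Write $B=I+z_0C$ with $\|C\|_\infty=1$, so that
$|z_0|\lesssim\epsilon$. By Lemma \ref{lem:res}, the resolvents of $D_{I+zC}$ depend
holomorphically on $z$ for $|z|<\varepsilon_p$. For $\psi\in H^\infty_0$, the function
$z\mapsto\inp{\psi(D_{I+zC})f}g$ is therefore holomorphic. By Theorem
\ref{thm:main}(ii) it is bounded by a multiple of
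$\|\psi\|_\infty\|f\|_p\|g\|_{p'}$. The Schwarz lemma gives
$\|\psi(D_B)-\psi(D)\|_{L^p\to L^p}\lesssim\|\psi\|_\infty|z_0|$, and the convergence
lemma extends this to $\psi=\sgn$.
\end{proof}

\end{document}
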